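# Uniqueness in the inverse problem for multi-velocity wave systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** A multi-velocity system consists of several wave equations on a compact manifold, each with its own Riemannian metric, coupled through lower order terms. We prove that sources and observations in an arbitrarily small open set determine the manifold and all the coefficients up to one diffeomorphism. The result covers any number of distinct isotropic velocities in dimension at least three. Under a non-flatness condition on the coupling, it also covers two or three strictly ordered anisotropic velocities in dimension at least two. Nothing is assumed about geodesics. The proof rests on a Holmgren-type theorem for kernels of operators that intertwine two elliptic systems with smooth coefficients.

Bibliography: 15 items.

## 1. Introduction

### 1.1. About the paper

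Gel'fand's inverse problem asks whether a manifold and an elliptic operator on it are determined by waves excited and observed in an accessible part of the manifold. For the scalar wave equation it was solved by Belishev and Kurylev [1] with the *boundary control method*; see [2], [3].

The method depends on the coincidence of two regions: the one that waves can reach in a given time, and the one in which they can be shaped at will. The coincidence follows from Tataru's theorem [4]. It persists for systems whose components all have the same velocity [5], [6].

With several velocities, the first region is governed by the fastest wave and the second by the slowest [7], [8]. Between the fronts there are waves that cannot be controlled. This is the long-standing obstacle to extending the method to multi-velocity systems (see [2]). We overcome it for systems coupled through lower order terms.

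### 1.2. Multi-velocity systems

Let $M$ be a smooth compact connected manifold of dimension $n\ge2$, possibly with boundary, and let $M^\circ$ be its interior. The elements of $\mathscr H=L_2(M;\mathbb R^N)$ are regarded as half-densities, so a diffeomorphism $F$ acts on them by a unitary operator $F_*$.

We consider formally symmetric operators with smooth real coefficients of the local form
$$
L=-\operatorname{diag}(g_1^{kl},\dots,g_N^{kl})\,\partial_k\partial_l+A^k\partial_k+V. \tag{1.1}
$$
Here $A^k$ and $V$ are matrices, and the quadratic forms $g_i(x,\xi)=g_i^{kl}(x)\xi_k\xi_l$ satisfy
$$
g_1(x,\xi)>\dots>g_N(x,\xi)>0,\qquad \xi\ne0. \tag{1.2}
$$
With the Dirichlet condition, $L$ is self-adjoint in $\mathscr H$.

Fix a nonempty open set $\mathscr O\subset M^\circ$. A source $f\in C_0^\infty((0,\infty)\times\mathscr O)$ produces the wave $u^f$:
$$
u_{tt}+Lu=f,\qquad u|_{t=0}=u_t|_{t=0}=0,\qquad u|_{\partial M}=0 .
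$$
The data of the inverse problem are given by the *response operator* $Rf=u^f|_{(0,\infty)\times\mathscr O}$.

We compare two such systems, $(M,L)$ and $(M',L')$, that share the set $\mathscr O$. There are two cases.

**Isotropic case.** Here $n\ge3$, and within each system the forms $g_i$ are pointwise proportional. Their conformal class is unknown. The number $N$ and the lower order terms are arbitrary.

**Anisotropic case.** Here $n\ge2$, and two conditions are imposed.

1. At no point of $M$ are there nonzero covectors $\xi,\zeta$ and indices $i,k<N$ with
$$
g_i(\xi)\le g_{i+1}(\zeta),\qquad g_k(\zeta)\le g_{k+1}(\xi). \tag{1.3}
$$
2. For some $r\in\{0,1\}$, the off-diagonal entries of $L$ and $L'$ have order at most $r$, and the following graph on $\{1,\dots,N\}$ is connected for each $x\in M^\circ$. The indices $i\neq j$ are joined if some coefficient of order $r$ in $L_{ij}$ does not vanish to infinite order at $x$.

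Condition 1 is automatic for $N\le3$. Indeed, by symmetry we may then take $i\le k\le i+1$, and (1.3) would give
$$g_k(\zeta)\le g_{k+1}(\xi)<g_i(\xi)\le g_{i+1}(\zeta)\le g_k(\zeta).$$
It is also automatic for proportional forms, so it holds in both cases. For two equations coupled by a matrix potential, condition 2 says that $V_{12}$ has no zeros of infinite order.

### 1.3. Results and comments

The main result, Theorem 2, is the following. *In both cases, $R=R'$ implies that $L'=F_*LF_*^{-1}$ for a diffeomorphism $F\colon M\to M'$ equal to the identity on $\mathscr O$.* Trapped geodesics and conjugate points are allowed for all the metrics.

The two-velocity system in one dimension was studied in [9]. In higher dimensions most of the work concerns the Lamé system. Its two speeds have been recovered from travel times under a simplicity assumption [10] or a convex foliation assumption [11]. A recent preprint [12] recovers the Lamé moduli of a Euclidean body from static data. We know of no earlier result that recovers several unknown metrics and their coupling without a hypothesis on geodesics.

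Equality of the responses gives a unitary operator $U$ with $UL=L'U$, an analogue of the transformation operator of Gel'fand and Levitan [13]. We study the support of its kernel in $M\times M'$. Theorem 1 shows that this support obeys Holmgren's theorem, although the coefficients are only smooth. The proof of Theorem 1 combines Hörmander's convexified Carleman weights [14, Ch. 28] with Gaussian regularization, an idea due to Robbiano [15] and Tataru [4]. Here the regularization is supplied by the heat semigroups of $L$ and $L'$.

The lack of control allows the support to open into a cone at the edge of the region where the systems are known to agree. A convexity argument rules out this cone when $n\ge2$. Moments of the kernel then force the remaining width of the support to vanish.

## 2. Unique continuation

### 2.1. Definitions and general facts

Let $\Pi_\lambda$ be the eigenprojectors of $L$. The Laplace transform in time turns $R$ into the resolvent of $L$ restricted to $\mathscr O$. Hence $R=R'$ is equivalent to
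$$
(\Pi_\lambda f,h)=(\Pi'_\lambda f,h),\qquad f,h\in C_0^\infty(\mathscr O),\quad\lambda\in\mathbb R. \tag{2.1}
$$

**Convention 1.** Adding the same constant to both operators preserves (2.1), so we assume $L,L'\ge0$. A nonzero covector is called *normal* to a closed set $S$ at $z_0\in S$ if it equals $d\psi(z_0)$ for a smooth function $\psi$ whose restriction to $S$ has a local extremum at $z_0$.

We use the following standard facts.

**Proposition 1.**

1. The eigenvalues of $L$ satisfy $1+\lambda_k\asymp k^{2/n}$. Elements of $\bigcap_m\operatorname{Dom}L^m$ are smooth on $M$, and their eigenfunction expansions converge in $C^\infty(M)$.
2. The waves $\cos(t\sqrt L)f$ propagate with finite speed.
3. For sets $E_1,E_2\subset M$ at distance $\rho$, we have $\|1_{E_1}e^{-sL}1_{E_2}\|\le Ce^{-c\rho^2/s}$ for $0<s\le1$.

The last assertion is the Gaffney estimate. It follows by differentiating $\|e^{\kappa\operatorname{dist}(\cdot,E_2)}e^{-sL}f\|^2$ in $s$ and optimizing in $\kappa$.

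### 2.2. Solutions that admit a heat regularization

Let $Z$ be a Euclidean ball. Let $P$ and $Q$ be real second order matrix operators with smooth coefficients on $\overline Z$ and diagonal principal parts. The diagonal symbols $p_\alpha$ of $P$ may have any signature. Those of $Q$ are positive definite, as in (1.1).

**Lemma 1.** *Let $K$ be a real vector distribution in $Z$ with support $S$, and put $Z_\rho=\{z\in Z:\operatorname{dist}(z,S\cup\partial Z)>\rho\}$. Suppose that a smooth real function $w(s,z)$, $0<s\le1$, satisfies*
$$
Pw=0,\qquad \partial_sw+Qw=0,\qquad w(s)\to K\quad(s\to0), \tag{2.2}
$$
*and that, with fixed $m,c_0>0$ and all $\rho>0$,*
$$
\|w(s)\|_{H^2(Z)}\le Cs^{-m},\qquad \|w(s)\|_{L_2(Z_\rho)}\le C_\rho s^{-m}e^{-c_0\rho^2/s}. \tag{2.3}
$$
*Then every normal to $S$ is a zero of at least one $p_\alpha$.*

**Proof.** Suppose that $d\psi(0)$ is a normal at $0\in S$ on which no $p_\alpha$ vanishes. Changing the sign of $\psi$ if necessary and subtracting $\psi(0)+|z|^2$, we may assume that $\psi(0)=0$ and that, in a ball $\{|z|\le3\rho_0\}\subset Z$,
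$$
\psi\le-|z|^2\ \text{ on }S,\qquad |p_\alpha(z,d\psi)|\ge c .
$$

Choose cutoff functions as follows:

- $\chi_1\in C_0^\infty(|z|<2\rho_0)$ equals 1 for $|z|\le\rho_0$;
- $\chi_2\in C_0^\infty(-2,2)$ equals 1 on $[-1,1]$;
- $\chi_3\in C_0^\infty(1,4)$ equals 1 near $[2,3]$.

Choose also a smooth $\beta\ge0$ with $\beta=0$ on $[2,3]$ and $\beta\ge e^2$ on $\operatorname{supp}\chi_3'$. For large $\lambda$ and small $h$, put
$$
\tau=\frac{a}{\lambda^2h},\qquad \mu=\lambda\tau,\qquad \Phi=\tau\bigl(e^{\lambda\psi}-\beta(s/h)\bigr),
$$
$$
v=e^\Phi\chi_1(z)\chi_2(\lambda\psi)\chi_3(s/h)\,w .
$$
The constant $a>0$ is chosen in part 1. We take $h$ so small that $\tau\ge\lambda$. Constants without a subscript $\lambda$ are independent of $\lambda$ and $h$, and unmarked norms are taken in $L_2(ds\,dz)$.

1\. Put $f_1=e^\Phi Pe^{-\Phi}v$ and $f_2=e^\Phi(\partial_s+Q)e^{-\Phi}v$. By (2.2), these functions are supported where a cutoff is differentiated. Where $\lambda\psi\le-1$ or $\chi_3'\ne0$, we have $\Phi\le\tau/e$.

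At the remaining points, either $\psi\ge1/\lambda$, or $|z|\ge\rho_0$ and $\psi\ge-2/\lambda$. For large $\lambda$, these points lie at distance at least $c/\lambda$ from $S$. Interpolating between the bounds (2.3), we find that the $H^1$-norm of $w(s)$ on this set is at most
$$C_\lambda h^{-m}e^{-c_1/(\lambda^2h)},\qquad h\le s\le4h.$$
Take $a=c_1/e^2$. Since $\Phi\le e^2\tau$ on $\operatorname{supp}v$, we obtain
$$
\|f_1\|+\|f_2\|\le C_\lambda h^{-m-1}e^{\tau/e}. \tag{2.4}
$$

2\. On $\operatorname{supp}v$ we have $|\nabla_z\Phi|\le C\mu$ and $|\partial_s\Phi|\le C\tau/h\le C\mu^2$. Multiplying $f_2$ by $v$, integrating, and using the ellipticity of $Q$, we get
$$
\|\nabla_zv\|^2\le C\mu^2\|v\|^2+C\|f_2\|^2. \tag{2.5}
$$

3\. Consider one component of $v$, still denoted by $v$, and the corresponding principal part $P_0=\partial_kp^{kl}\partial_l$. Write $p(\cdot,\cdot)$ for its bilinear form, and put $X=p\nabla\Phi$ and $q=p(\nabla\Phi,\nabla\Phi)$. Then
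$$
e^\Phi P_0e^{-\Phi}v=(P_0+q)v-(2X\cdot\nabla+\operatorname{div}X)v .
$$
We square this identity, keep only the cross term, and integrate by parts:
$$
\tfrac12\|e^\Phi P_0e^{-\Phi}v\|^2\ge\int\Bigl[2p^{jk}\partial_jv\,\partial_kX^l\,\partial_lv-(X\cdot\nabla p^{jk})\partial_jv\,\partial_kv+v\,p(\nabla v,\nabla\operatorname{div}X)+(X\cdot\nabla q)v^2\Bigr].
$$

On $\operatorname{supp}v$ we have $e^{\lambda\psi}\asymp1$. The first two terms of the integrand add up to
$$2\lambda\mu e^{\lambda\psi}p(\nabla\psi,\nabla v)^2+O(\mu|\nabla v|^2).$$
The third is $O(\lambda^2\mu|v||\nabla v|)$, and $\lambda^2\le\mu$. In the fourth,
$$X\cdot\nabla q=2\lambda\mu^3e^{3\lambda\psi}p(\nabla\psi,\nabla\psi)^2+O(\mu^3).$$
The lower order terms of $P$ contribute $O(|\nabla v|+\mu|v|)$ to $f_1$. Summing over the components gives
$$
\lambda\mu^3\|v\|^2\le C\|f_1\|^2+C\mu\|\nabla_zv\|^2+C\mu^3\|v\|^2. \tag{2.6}
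$$

4\. Insert (2.5) in (2.6), and fix $\lambda$ large enough to absorb $C\mu^3\|v\|^2$. Then $\|v\|\le C(\|f_1\|+\|f_2\|)$.

On a fixed neighborhood $Z'$ of $0$ and for $2h\le s\le3h$, all the cutoffs equal 1 and $\Phi\ge\tau/2$. By (2.4), the averages $h^{-1}\int_{2h}^{3h}w\,ds$ tend to zero in $L_2(Z')$ as $h\to0$. They also tend to $K$. Thus $0\notin S$, a contradiction. ∎

Two known continuation results [4], [7] follow at once.

**Corollary 1.**

1. *A solution of $(L-\lambda)u=0$ in a connected open set vanishes if it vanishes near one point.*
2. *Let $u=\cos(t\sqrt L)u_0$ with $u_0\in\bigcap_m\operatorname{Dom}L^m$. Let $z$ lie in a fixed compact part of an interior chart, and let $T$ be small. If $u$ vanishes near $[-T,T]\times\{z\}$, then $u_0(x)=0$ for $|x-z|<cT$.*

**Proof.** For assertion 1, take $P=Q=L-\lambda$ and $w=u$. Then $\operatorname{supp}u$ has no normals, so no ball in its complement can touch it. Hence the support is empty.

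For assertion 2, take $P=\partial_t^2+L$, $Q=-\partial_t^2+L$ and $w=e^{2s\partial_t^2}u$. This is a Gaussian convolution in $t$ of a function with bounded derivatives, so (2.2) and (2.3) hold.

If the assertion fails, the function $|x-z|/(1-t^2/T^2)$ attains a minimum $\kappa\in(0,cT)$ on $\operatorname{supp}u\cap\{|t|<T,\ |x-z|\le cT\}$. At a minimum point, the differential of $|x-z|-\kappa(1-t^2/T^2)$ is a normal. Its spatial part has length 1 and its time part has modulus at most $2c$. For small $c$ this contradicts Lemma 1. ∎

## 3. Transformation operator

### 3.1. Construction

Assume from now on that $R=R'$. By (2.1), the correspondence $\Pi_\lambda f\mapsto\Pi_\lambda'f$, $f\in C_0^\infty(\mathscr O)$, is a well-defined isometry. Its domain and range are the full eigenspaces. Indeed, an eigenfunction orthogonal to all $\Pi_\lambda f$ vanishes in $\mathscr O$, hence everywhere by Corollary 1.

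Summing over $\lambda$ gives a real unitary operator $U\colon\mathscr H\to\mathscr H'$ such that
$$
UL=L'U,\qquad Uf=f\quad\text{for } f\in L_2(\mathscr O). \tag{3.1}
$$
By Proposition 1, both $U$ and $U^*$ take test functions to smooth functions.

### 3.2. Normals to the support of the kernel

Let $K(x,y)$ be the Schwartz kernel of $U$, and let $S\subset M^\circ\times M'^\circ$ be its support. The letter $x$ refers to $M$ and $y$ to $M'$.

**Theorem 1.** *If $(\xi,\eta)$ is normal to $S$ at $(x,y)$, then*
$$
g_i(x,\xi)=g'_j(y,\eta)\quad\text{for some } i,j. \tag{3.2}
$$

**Proof.** Let $\varphi_k$ be an orthonormal eigenbasis of $L$, and put $\varphi_k'=U\varphi_k$. The operator $e^{-sL'}Ue^{-sL}$ has the kernel
$$
w(s,x,y)=\sum_ke^{-2s\lambda_k}\varphi_k(x)\otimes\varphi'_k(y).
$$
It satisfies (2.2) with $P=L_x-L'_y$ and $Q=L_x+L'_y$. Both operators have diagonal principal parts, and the symbols of $P$ are $g_i(x,\xi)-g'_j(y,\eta)$. The first bound in (2.3) follows from elliptic regularity and the growth of $\lambda_k$.

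For the second bound, cover $Z_\rho$ by finitely many products $B\times B'$ of balls of radius $\rho/8$ such that $2B\times2B'$ misses $S$. Then $1_{2B'}U1_{2B}=0$, and Proposition 1 gives
$$
\|1_{B'}e^{-sL'}Ue^{-sL}1_B\|\le Ce^{-c\rho^2/s}.
$$
The trace norm of this operator is $O(s^{-n/2})$. The squared $L_2$-norm of its kernel is at most the product of the operator norm and the trace norm. Hence (2.3) holds and Lemma 1 applies. ∎

## 4. Width of the support

### 4.1. Local setting

Throughout this section we are given charts centered at $x_0\in M^\circ$ and $y_0\in M'^\circ$. We assume that in these charts $Uf=f$ for all $f$ supported near $0$ in the set $\{d<0\}$, where
$$
d(x)=x_n-|x'|^2,\qquad x=(x',x_n).
$$
On this set $L=L'$, and, by unitarity, $Uu=u$ and $U^*u'=u'$ for arbitrary $u$ and $u'$. Our aim is to show that $U$ is induced by a diffeomorphism on a full neighborhood of $x_0$.

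Fix a cutoff $\chi$ equal to 1 near $x_0$, and let $e_1=(1,0,\dots,0)\in\mathbb R^N$. Near $0$, the smooth functions
$$
\frac{(U(\chi x_ke_1))_1}{(U(\chi e_1))_1},\qquad k=1,\dots,n, \tag{4.1}
$$
agree with $y_k$ on $\{d\le0\}$. They therefore form a chart near $y_0$ in which our assumption still holds.

**Convention 2.** From now on $y_k$ denotes the coordinates (4.1). We write $\nu=(0,\dots,0,1)$ for the differential of $d$ at $0$.

**Lemma 2.** *If $(x,y)\in S$ and one of the two points is sufficiently close to $0$, then the other lies in the chart, and*
$$
|x-y|\le C\min\{d(x)_+,d(y)_+\}. \tag{4.2}
$$

**Proof.** Let $x$ be close to $0$. Take $z\ne x$ close to $0$ with $d(z)<0$, and put $T=2|x-z|/c$, with $c$ from Corollary 1.

Let $f\in C_0^\infty(M'^\circ)$ vanish on the ball $|y-z|\le C_1T$. If $C_1$ is large enough, $\cos(t\sqrt{L'})f$ vanishes near $[-T,T]\times\{z\}$. So does $\cos(t\sqrt L)U^*f$, since the two waves agree on $\{d<0\}$. By Corollary 1, $U^*f$ vanishes on the ball of radius $2|x-z|$ about $z$.

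Thus $(x,y)\in S$ implies $|y-z|\le C_1T$. Taking the infimum over $z$ gives $|x-y|\le Cd(x)_+$. The argument is symmetric in $x$ and $y$. ∎

Fix a small closed ball $W$ centered at $0$. For small $t>0$ define the *width* and the *discrepancy*
$$
\omega(t)=\sup\{|x-y|:(x,y)\in S,\ y\in W,\ y_n\le t\},
$$
$$
\delta(t)=\max_i\ \sup\{|g_i(y)-g'_i(y)|: y\in W,\ y_n\le t\}.
$$
Only the small cap $|y'|^2<y_n\le t$ contributes to these suprema. Since $g_i=g_i'$ on $\{d\le0\}$, we have $\delta(t)=O(t^p)$ for every $p$. Lemma 2 gives $\omega(t)=O(t)$.

### 4.2. Closing the cone

**Lemma 3.** *We have $\omega(t)=o(t)$.*

**Proof.** Let $\Sigma$ be the set of limit points of $(x-y)/d(y)$ as $(x,y)\in S$ tends to $(0,0)$ with $d(y)>0$. It is compact by (4.2). It suffices to prove that $\Sigma\subset\{0\}$. Equivalently, we must show that the open convex set
$$
\Gamma=\{\xi\in\mathbb R^n:\ 1+\xi\cdot v>0\ \text{ for all }v\in\Sigma\}
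$$
is all of $\mathbb R^n$.

Clearly $0\in\Gamma$. The bound $|x-y|\le Cd(x)_+$ gives $|v|\le C(1+\nu\cdot v)_+$ on $\Sigma$, so $\nu\in\Gamma$ as well.

1\. Let $\xi\in\partial\Gamma$, and put $\psi(x,y)=d(y)+\xi\cdot(x-y)$. The minimum of $1+\xi\cdot v$ on $\Sigma$ is zero. Hence there are points $z_k=(x_k,y_k)\in S$ tending to $0$ such that $t_k=d(y_k)>0$ and $\psi(z_k)=o(t_k)$. Moreover, $\psi\ge-o(t_k)$ uniformly on $S\cap\{|z-z_k|\le t_k/4\}$.

The minimum of $\psi+|z-z_k|^2/t_k$ on this set is therefore attained at distance $o(t_k)$ from $z_k$. The resulting normals converge to $(\xi,\nu-\xi)$. By Theorem 1,
$$
g_i(\xi)=g_j(\xi-\nu)\quad\text{for some }i,j, \tag{4.3}
$$
where the forms are evaluated at $0$.

2\. Introduce the sets
$$
\mathscr A=\bigcup_{i<N}\{\xi:g_i(\xi)\le g_{i+1}(\xi-\nu)\},\qquad
\mathscr B=\bigcup_{k<N}\{\xi:g_k(\xi-\nu)\le g_{k+1}(\xi)\}.
$$
By (1.2), $\mathscr A$ is a union of solid ellipsoids, each containing $0$ but not $\nu$. Likewise, $\mathscr B$ is a union of solid ellipsoids containing $\nu$ but not $0$. The sets $\mathscr A$ and $\mathscr B$ are disjoint by condition 1 of §1.2.

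A solution of (4.3) lies in $\mathscr A$ if $i<j$, and in $\mathscr B$ if $i>j$. If $i=j$, it lies on one of $N$ hyperplanes through $\nu/2$.

3\. Suppose that $\partial\Gamma\ne\varnothing$. Radial projection from the interior point $\nu/2$ maps $\partial\Gamma$ homeomorphically onto an open subset of the unit sphere. Thus the points outside the hyperplanes are dense in $\partial\Gamma$, and $\partial\Gamma\subset\mathscr A\cup\mathscr B$.

In particular, $\partial\Gamma$ is compact. Since $n\ge2$, the sphere is connected, so the projection is onto. Hence $\Gamma$ is bounded and $\partial\Gamma$ is connected.

It follows that $\partial\Gamma$ lies entirely in $\mathscr A$ or entirely in $\mathscr B$. In the first case $\Gamma\subset\mathscr A$, because $\mathscr A$ is star-shaped about $0\in\Gamma$. This contradicts $\nu\in\Gamma$. The second case similarly contradicts $0\in\Gamma$. ∎

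### 4.3. The discrepancy controls the width

**Lemma 4.** *For sufficiently small $t$ and $0<t'<t$,*
$$
\omega(t')\le C\,\frac{t\,\delta(t)+\omega(t)^2}{t-t'}. \tag{4.4}
$$

**Proof.** Choose a basis of covectors $\theta_1,\dots,\theta_n$ so close to $\nu$ that their inner products with $\nu$ are positive for every $g_i(0)$. Define the norm $|z|_*=\max_k|\theta_k\cdot z|$, and write $\delta=\delta(t)$. Consider the maximum $\mathcal M$ of
$$
(|x-y|_*+\delta)(t-y_n)
$$
on the compact set $\{(x,y)\in S:y\in W,\ 0\le y_n\le t\}$.

Suppose that $\mathcal M>t\delta$. At a maximum point we then have $x\ne y$, so $y$ lies in the open cap $|y'|^2<y_n<t$. Choose $\theta\in\{\pm\theta_k\}$ with $\theta\cdot(x-y)=|x-y|_*$. The smooth function $(\theta\cdot(x-y)+\delta)(t-y_n)$ has a local maximum on $S$ at this point. Theorem 1 gives
$$
g_i(x,\theta)=g'_j(y,\theta+\kappa\nu),\qquad \kappa=\frac{|x-y|_*+\delta}{t-y_n}>0 .
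$$

We claim that $\kappa\ge\kappa_0$ for a fixed small $\kappa_0>0$. Otherwise (1.2) forces $i=j$. By the choice of $\theta$,
$$
c\kappa\le|g'_i(y,\theta+\kappa\nu)-g_i'(y,\theta)|=|g_i(x,\theta)-g'_i(y,\theta)|\le C(|x-y|_*+\delta)\le Ct\kappa,
$$
which is impossible for small $t$.

Therefore $\mathcal M=(|x-y|_*+\delta)^2/\kappa\le C(\omega(t)+\delta)^2$. Since $\delta\le t$, in either case $\mathcal M\le C(t\delta+\omega(t)^2)$. This proves (4.4). ∎

**Corollary 2.** *We have $\omega(t)=O(t^p)$ for every $p$.*

Indeed, Lemmas 3 and 4 give $\omega(t/2)\le C_pt^p+2^{-p-1}\omega(t)$ for small $t$. Iteration shows that $t^{-p}\omega(t)$ is bounded.

### 4.4. The width controls the discrepancy

For a smooth vector function $f$ in the chart, write $Uf$ for $U(\chi f)|_W$. We take $W$ so small that, by Lemma 2, this involves only points near which $\chi=1$. Then $L'Uf=ULf$ on $W$.

Applying $U$ column by column, define the smooth matrix functions
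$$
m_0=U[I],\qquad m^k=U[x_kI]-y_km_0 .
$$
These are the moments of $K$ of orders zero and one. On $\{d\le0\}$ we have $m_0=I$ and $m^k=0$. The choice (4.1) gives
$$
(m^k)_{11}=0. \tag{4.5}
$$

**Convention 3.** Let $W'$ be the ball concentric with $W$ of half its radius. Consider all small $t$ and $\varepsilon$ with $\omega(t)\le\varepsilon$ and $0<\varepsilon<t$, and put
$$D=W'\cap\{y_n\le t-\varepsilon\}.$$
A smooth function $u$ on $W$, independent of $t$ and $\varepsilon$, has *size* $p$ if
$$\|u\|_{C^k(D)}\le C_{k,\gamma}\,\varepsilon^{p-\gamma}$$
for all $k$, all $\gamma>0$, and all such $t,\varepsilon$. A differential operator has size $p$ if its coefficients do. We write $u\equiv v$ if $u-v$ has size 2.

The sets $D$ are convex and contain a fixed half-ball. Hence the inequalities
$$\|u\|_{C^k(D)}\le C\|u\|_{L_2(D)}^{1-\gamma}\|u\|_{C^{k'}(W)}^\gamma,\qquad k'=k'(k,\gamma),$$
hold with uniform constants. It is therefore enough to check the size in $L_2(D)$ or in the supremum norm.

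We also need a division rule:
$$
qu\equiv0\ \text{ and }\ \partial^\alpha q\ne0\text{ everywhere on }W\quad\Longrightarrow\quad u\equiv0. \tag{4.6}
$$
To prove it, put $p=|\alpha|$ and $\sigma=\sup_D|u|$. By the quotient rule, $u^{p+1}\partial^\alpha q$ is a sum of products of one derivative of $qu$ and $p$ derivatives of $u$, all of orders from $0$ to $p$. Interpolation gives $\sigma^{p+1}\le C\varepsilon^{2-\gamma}\sigma^{p(1-\gamma)}$. Since $\gamma$ is arbitrary, (4.6) follows.

**Lemma 5.** *If $W$ is small enough, then $g'_i\equiv g_i$ for all $i$. In particular,*
$$
\omega(t)\le\varepsilon\quad\Longrightarrow\quad\delta(t-\varepsilon)\le C\varepsilon^{15/8}. \tag{4.7}
$$

**Proof.** 1\. Put $T=m_0+m^k\partial_k$. We show that
$$
m^k\text{ has size }1,\qquad Uf\equiv Tf\quad\text{for every smooth }f. \tag{4.8}
$$
Let $B$ be a ball of radius $\varepsilon$ centered at $z\in D$. The definition of $\omega$ and the unitarity of $U$ give
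$$
\|Uh\|_{L_2(B)}\le\|h\|_{L_2(3B)}.
$$
Since $m^k=U[(x_k-z_k)I]-(y_k-z_k)m_0$, we get $\|m^k\|_{L_2(B)}\le C\varepsilon^{1+n/2}$.

The operator $U-T$ annihilates affine functions. Subtracting from $f$ its first order Taylor polynomial at $z$, we obtain $\|(U-T)f\|_{L_2(B)}\le C_f\varepsilon^{2+n/2}$. Covering $D$ by $O(\varepsilon^{-n})$ such balls proves (4.8).

2\. Apply (4.8) to $f$ and to $Lf$, where $f$ runs over the vector monomials of degree at most 3. We obtain the relation between differential operators
$$
L'T\equiv TL. \tag{4.9}
$$
For $i\ne j$, the form $g_i-g'_j$ is definite on $W$. The third order terms of (4.9) therefore show that the off-diagonal entries of $m^k$ have size 2. Also, $L'm_0-m_0L$ has size 1. Its second order terms show that the off-diagonal entries of $m_0$ have size 1.

Let $E$ be the diagonal part of $m_0$. It is invertible on $W$. Then
$$
E^{-1}T\equiv I+G,\qquad G=\operatorname{diag}(v_1,\dots,v_N)+b .
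$$
Here the $v_i$ are real vector fields, $b$ is a matrix with zero diagonal, and $G$ has size 1. The fields $v_i$ vanish on $\{d\le0\}$, and $v_1=0$ by (4.5).

Put $\widetilde L=E^{-1}L'E$. Relation (4.9) shows first that $\widetilde L-L$ has size 1, and then that
$$
\widetilde L-L\equiv[G,L]. \tag{4.10}
$$
The diagonal second order terms of (4.10) read
$$
g'_i-g_i\equiv\mathcal L_{v_i}g_i, \tag{4.11}
$$
where $\mathcal L$ is the Lie derivative. It remains to prove that $v_i\equiv0$ for all $i$.

3\. Consider the isotropic case. Since $v_1=0$, we have $g_1'\equiv g_1$. By proportionality and (4.11), the trace-free part $h_i$ of $\mathcal L_{v_i}g_1$ has size 2.

For $n\ge3$, the classical prolongation of the conformal Killing equation expresses all third derivatives of $v_i$ linearly, with smooth coefficients, in terms of the derivatives of $v_i$ and $h_i$ of order at most 2. Along each line $y'=\mathrm{const}$, this is a linear system of ordinary differential equations for the 2-jet of $v_i$. Its initial data at $d=0$ vanish, and its source has size 2. Gronwall's inequality gives $v_i\equiv0$.

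4\. Consider the anisotropic case. For $i\ne j$, the second order terms in the $(j,i)$ entry of (4.10) give
$$
(g_j-g_i)(\xi)\,b_{ji}+(A^k_{ji}\xi_k)\,\bigl((v_j-v_i)\cdot\xi\bigr)\equiv0 .
$$
At each point choose a unit covector $\xi$ that annihilates $v_j-v_i$. By (1.2) we get $b\equiv0$. The norm of a product of two linear forms is comparable to the product of their norms, so
$$
A^k_{ji}\,(v_j-v_i)\equiv0\quad\text{for all }k.
$$
If $r=0$, neither $L$ nor $\widetilde L$ has off-diagonal first order terms. The first order terms of (4.10) then give
$$
V_{ji}\,(v_j-v_i)\equiv0 .
$$
For either value of $r$, (4.6) shows that $v_i\equiv v_j$ whenever $i$ and $j$ are joined in the coupling graph at $x_0$. This graph is connected and $v_1=0$. Hence $v_i\equiv0$ for all $i$. ∎

### 4.5. Vanishing of the width

**Lemma 6.** *In the coordinates of Convention 2, $Uf=f$ for all $f$ supported in a sufficiently small neighborhood of $x_0$.*

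**Proof.** Let $\omega(t)\le\varepsilon$ and $2\varepsilon^{1/4}<t$. Apply (4.4) to the pair $t-2\varepsilon^{1/4}<t-\varepsilon$, and use (4.7). For small $\varepsilon$ we obtain
$$
\omega(t-2\varepsilon^{1/4})\le C\varepsilon^{13/8}\le\varepsilon^{3/2}. \tag{4.12}
$$

By Corollary 2, we can start from a small $t_0$ with $\varepsilon_0=t_0^8$. Put $\varepsilon_{k+1}=\varepsilon_k^{3/2}$ and $t_{k+1}=t_k-2\varepsilon_k^{1/4}$. The total decrease of $t_k$ is at most $4t_0^2<t_0/2$. Hence (4.12) can be iterated indefinitely, and $\omega(t_0/2)=0$.

We may now let $\varepsilon\to0$ in Convention 3, with $t=t_0/2$. Parts 1 and 2 of the preceding proof show that, near $0$, the matrix $m_0$ is diagonal and $Uf=m_0f$.

If $f$ is supported close enough to $0$, Lemma 2 shows that $Uf$ vanishes outside this neighborhood. By unitarity, the diagonal entries of $m_0$ equal $\pm1$ near $0$. Since $m_0(0)=I$, they equal 1. ∎

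## 5. Determination of the system

### 5.1. Continuation of the diffeomorphism

Call $x\in M^\circ$ *regular* if there is a diffeomorphism $F$ of a neighborhood of $x$ onto an open subset of $M'^\circ$ such that $Uf=F_*f$ for all $f$ supported in that neighborhood. The regular points form an open set $\Omega$, and $\Omega\supset\mathscr O$ by (3.1). Distances and volumes below refer to the metrics dual to $g_1$ and $g_1'$.

*Step 1.* The germs $F$ are determined by $U$, so they define a local diffeomorphism $F\colon\Omega\to M'^\circ$. It is injective because $U$ is. By (3.1) it carries $L$ to $L'$, and so it is a local isometry.

By unitarity, $\varphi_k'=F_*\varphi_k$ on $F(\Omega)$. If half-densities are measured against the Riemannian volumes, this gives
$$
|\varphi_k(x)|=|\varphi'_k(F(x))|,\qquad x\in\Omega. \tag{5.1}
$$
By Proposition 1 and the Dirichlet condition, the common zeros of all the $\varphi_k$ are exactly the points of $\partial M$. The same holds on $M'$.

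*Step 2.* Suppose that $\Omega\ne M^\circ$. Then there is a small geodesic ball $B\subset\Omega$ with $\overline B\subset M^\circ$ whose boundary contains a point $x_0\notin\Omega$. The map $F|_B$ is Lipschitz, so it has a limit $y_0$ at $x_0$. By (5.1), $y_0\in M'^\circ$.

Replace $B$ by a much smaller ball, internally tangent to it at $x_0$, with center $z$. On this ball
$$F=\exp_{F(z)}\circ\, dF(z)\circ\exp_z^{-1},$$
and the right-hand side is a diffeomorphism near the closure of the ball.

Choose a chart at $x_0$ in which $B=\{x_n<|x'|^2\}$, and transfer it to $y_0$ by this diffeomorphism. We are now in the setting of §4.1. By Lemma 6 the point $x_0$ is regular, a contradiction. Hence $\Omega=M^\circ$ and $U=F_*$.

*Step 3.* The map $F$ extends continuously to $M$. Its image is compact, and it is dense because $U$ is onto. By (5.1), $F(\partial M)\subset\partial M'$. Thus $F$ is an isometry of $M^\circ$ onto $M'^\circ$. It preserves the distance to the boundary and the normal geodesics, so it extends to a diffeomorphism of $M$ onto $M'$.

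This proves the main result.

**Theorem 2.** *Let $(M,L)$ and $(M',L')$ be systems of the form (1.1), (1.2) that share a nonempty open interior set $\mathscr O$. Suppose that they fall under the isotropic or the anisotropic case of §1.2. If $R=R'$, then there is a diffeomorphism $F\colon M\to M'$ such that*
$$
F|_{\mathscr O}=\mathrm{id},\qquad L'=F_*LF_*^{-1}.
$$
*In particular, $F$ is an isometry for all $N$ metrics simultaneously.*

### 5.2. Boundary spectral data

**Corollary 3.** *Let two systems, in either case of §1.2, coincide in a neighborhood of a common boundary point. Suppose that they have orthonormal eigenbases with the same eigenvalues and the same normal derivatives on the boundary near that point. Then $L'=F_*LF_*^{-1}$ for a diffeomorphism $F\colon M\to M'$ equal to the identity near that point.*

**Proof.** Extend the coefficients smoothly across the boundary, and extend $\varphi_k-\varphi_k'$ by zero. Since its Cauchy data vanish, the extension solves $(L-\lambda_k)u=0$ in a ball independent of $k$. It is zero by Corollary 1. Thus (2.1) holds on the interior half of the ball, and Theorem 2 applies. ∎

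### Comments

If $M$ and $M'$ are Euclidean domains, $n\ge3$, and both systems have symbols of the form $c_i(x)^2|\xi|^2$, then $F$ is conformal. By Liouville's theorem it is the identity, so all the coefficients are determined exactly.

In the anisotropic case some condition on the coupling is unavoidable. Suppose that one component is uncoupled from the others in a ball away from $\mathscr O$. A diffeomorphism supported in that ball can then be applied to this component alone without changing $R$. We have not described the full ambiguity for couplings with zeros of infinite order.

Condition 1 of §1.2 is used only in Lemma 3. We do not know whether it can be dropped for four or more anisotropic velocities. Intersecting characteristic cones and finite observation time are not treated here. Nor is general anisotropic elasticity, whose principal part is not diagonal.
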